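\documentclass[aps,prl,preprint,amsmath,amssymb,nofootinbib]{revtex4-1}
\newcommand{\statement}[2]{\par\medskip\noindent{\bf #1.} {\it #2}\par\medskip}
\newcommand{\pf}{\par\noindent{\it Proof.} }
\newcommand{\done}{\hfill$\square$\par\medskip}
\newcommand{\supp}[1]{\par\bigskip\centerline{\bf #1}\nopagebreak\bigskip}

\begin{document}

\title{Twisted instability of quantum vortices of every charge:\\
an exact criterion from the Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a vortex line of any charge $n\ge2$ in a uniform Bose--Einstein
condensate is dynamically unstable at zero temperature, and we determine which
twisted perturbations grow. For each azimuthal symmetry the unstable axial
wavenumbers form a single band, whose edge is given by a variational principle
and obeys explicit bounds. The growing modes are counted exactly; without
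twist, there is one for each direction of negative energy. The instability
persists in the nonlinear dynamics and in every sufficiently wide cylindrical
harmonic trap.
\end{abstract}

\maketitle

The phase of a superfluid winds an integer number $n$ of times around a vortex
line. The kinetic energy of the surrounding flow scales as $n^2$, so a
multi-charged vortex can lower its energy by splitting. At zero temperature,
however, energy is conserved, and this argument does not decide whether small
disturbances of the vortex grow.

Atomic Bose--Einstein condensates allow the question to be put to experiment.
Splitting has been seen for $n=2$ \cite{Shin} and $n=4$ \cite{Isoshima}.
Telles {\it et al.} \cite{Telles} reported that an $n=4$ vortex decays in a
twisted manner, into intertwined helical lines, and reproduced the effect
numerically. Intertwining had been predicted for $n=2$
\cite{Mottonen,Huhtamaki,Mateo} and was later simulated for higher charges
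\cite{Rabina}. Computed spectra of trapped vortices show windows of stability
and of instability, which alternate as the interaction strength is raised
\cite{Pu,Kawaguchi,Lundh,Kollar}.

The uniform condensate has proved more delicate. Early simulations found
multi-charged vortices to be very long lived \cite{Aranson}. For the double
vortex in the plane, Jonsson {\it et al.} \cite{Jonsson} reported a proof of
instability and computed the complex frequency, leaving higher charges for
future work. Takeuchi {\it et al.} \cite{Takeuchi} found numerically that its
growth rate is only about $1/180$ of its oscillation frequency. Numerical and
WKB studies have traced the growth to superradiant emission of sound by a
negative-energy mode of the core \cite{Giacomelli,Patrick}. To our knowledge,
the rigorous results for higher charges concern only the energy. Its second
variation has negative directions \cite{OS}, which have recently been counted
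for $n=2,3$ \cite{delPino} and, with computer assistance, for $4\le n\le8$
\cite{Rens}.

In this letter we prove dynamical instability for every charge $n\ge2$, and give
a necessary and sufficient condition for growth at each azimuthal symmetry and
axial wavenumber. No numerical input is used. Complete proofs are in the
Supplementary Material.

We describe the condensate by the Gross--Pitaevskii equation (GPE)
\begin{equation}
i\partial_t\psi=\left(-\nabla^2+V+|\psi|^2-1\right)\psi .
\label{gpe}
\end{equation}
The units of length and time are the healing length $\xi=\hbar/\sqrt{2m\mu}$
and $\hbar/\mu$, where $m$ is the atomic mass and $\mu$ the chemical potential.
Until further notice $V=0$. The straight vortex is $\psi_n=f(r)e^{in\theta}$,
with density $\rho=f^2$ and
\begin{equation}
\Delta_r f=\left(\frac{n^2}{r^2}+\rho-1\right)f,
\qquad \Delta_r=\partial_r^2+\frac1r\partial_r .
\label{profile}
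\end{equation}
The profile rises from $0$ to $1$ with $f'>0$ for $r>0$, and
$f=\alpha r^n[1+O(r^2)]$ near the axis, with $\alpha>0$ \cite{Herve}. Inserting
\[
\psi=e^{in\theta}\left[f+u(r)e^{i(\ell\theta+kz-\omega t)}
+v^*(r)e^{-i(\ell\theta+kz-\omega^* t)}\right]
\]
and linearizing gives the Bogoliubov equations for $w=(u,v)$,
\begin{equation}
Q_{\omega,k}\,w=0,\qquad Q_{\omega,k}=L_\ell+k^2-\omega\sigma,
\qquad \sigma={\rm diag}(1,-1),
\label{bdg}
\end{equation}
where
\begin{equation}
L_\ell=-\Delta_r-1+\frac1{r^2}
\begin{pmatrix}(n+\ell)^2&0\\0&(n-\ell)^2\end{pmatrix}
+\rho\begin{pmatrix}2&1\\1&2\end{pmatrix}
\end{equation}
is the second variation of the energy. We call $(\ell,k)$ a channel; for
$k\ne0$ the perturbation is twisted, with pitch $2\pi\ell/|k|$. The symmetry
$(u,v,\ell,k,\omega)\to(v^*,u^*,-\ell,-k,-\omega^*)$ lets us take $\ell\ge0$.
A mode is a nonzero solution of Eq.~(\ref{bdg}) that is regular on the axis and
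square integrable with weight $r$. A mode with ${\rm Im}\,\omega>0$ is called
unstable, and so is its channel. Two frequencies will matter:
\begin{equation}
\omega_s(k)=\sqrt{k^4+2k^2},\qquad
\omega_0=\min\left\{1,\frac{2\ell}{n+2}\right\}.
\end{equation}
The first is the lowest frequency of sound with axial wavenumber $k$.

\statement{Theorem 1}{For all $n\ge1$ and $\ell\ge0$ there is a number
$k_*=k_*(n,\ell)\ge0$ with the following properties.

(a) The channel $(\ell,k)$ is unstable if and only if $|k|<k_*$. Moreover
$\omega_s(k_*)\le\omega_0$.

(b) If $\ell\ge2$ and $\omega_s(k)\le\omega_0$, the number of unstable modes,
counted with algebraic multiplicity, equals the number of negative eigenvalues
of the self-adjoint operator
\begin{equation}
L_\ell+k^2-\omega_s(k)\,\sigma .
\label{criterion}
\end{equation}

(c) $k_*=0$ unless $2\le\ell\le2n-2$. If $2\le\ell\le n$, then $k_*>0$, and the
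channel is unstable whenever
\begin{equation}
n(n+\ell-1)\,k^2+2n(\ell-1)\,\omega_s(k)\le(\ell-1)^2 .
\label{explicit}
\end{equation}}

Thus every multi-charged vortex has growing helical perturbations of either
handedness, even when the density does not vary along its axis. Part (a) gives
$k_*^2\le\sqrt2-1$, so no mode with axial wavelength below $9.7\,\xi$ grows,
whatever the charge. For the charge $n=4$ of Ref.~\cite{Telles}, parts (a) and
(c) give
\[
0.077<k_*(4,2)<0.45,\qquad 0.15<k_*(4,3)<0.65,\qquad 0.22<k_*(4,4)<0.65 .
\]

At $k=0$ the operator (\ref{criterion}) is $L_\ell$ itself. For untwisted
perturbations, energetic and dynamical instability therefore coincide, including
multiplicities. Combined with the counts of Ref.~\cite{delPino}, this gives
exactly one unstable mode for $n=2$ (with $\ell=2$) and exactly three for $n=3$
(with $\ell=2,3,4$). The conditional, computer-assisted counts of
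Ref.~\cite{Rens} give $1,1,2,1,1$ unstable modes for $n=4$ and
$\ell=2,\dots,6$. Our proofs do not use these counts.

With twist the two notions differ. If $k_*>0$, there is a range of $|k|$ just
above $k_*$ in which a negative-energy mode still exists but has a real
frequency below $\omega_s(k)$. It is a helical wave bound to the core. The band
edge is the wavenumber at which this wave reaches the threshold for emitting
sound.

General theory says that a negative-energy mode inside the continuous spectrum
turns into a growing mode under a generic perturbation \cite{CPV}. The vortex
has no adjustable parameter, however, so its coupling to sound might vanish by
accident. The main step of the proof excludes this.

\statement{Theorem 2}{For all $n\ge1$, $\ell\ge0$ and real $k$, there is no
mode with real frequency $|\omega|>\omega_s(k)$.}

\noindent
Such a mode would carry no sound wave, and would decay exponentially far from
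the core. We follow it inwards, and confine the vector $(u,v)$ to a sector of
the plane. At low positive frequencies the sector widens as the axis is
approached, but it never leaves the half-plane $u\ge0$, and this forces $u$ to
diverge. The remaining frequencies need only a fixed sector. Embedded
eigenvalues have recently been excluded for ground-state solitons
\cite{CGP1,Kim}, and the axisymmetric channel of the $n=1$ vortex is analysed
in Refs.~\cite{CGP2,LSS}.

The growth survives in the full GPE. Start from any unstable channel. Among the
finitely many unstable modes of its harmonics $(j\ell,jk)$, $j\ge1$, all of
which have the same pitch, choose one with the largest growth rate
$\gamma={\rm Im}\,\omega$, and call its channel $(\ell,k)$ again.

\statement{Theorem 3}{There are constants $C,\zeta_0>0$ such that, for every
$0<\varepsilon<\zeta_0$, Eq.~(\ref{gpe}) has a $z$-periodic solution with
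$\|\psi(0)-\psi_n\|_{H^2}\le C\varepsilon$ over one period and
\begin{equation}
\Big|\,|\psi|^2-\rho-2f\,{\rm Re}\big[\zeta\,(u+v)\,
e^{i(\ell\theta+kz)}\big]\Big|\le C|\zeta|^2,
\qquad \zeta=\varepsilon e^{-i\omega t},
\label{nonlinear}
\end{equation}
everywhere in space, for all $t\ge0$ with $|\zeta|\le\zeta_0$. The function
$u+v$ is not identically zero.}

\noindent
An arbitrarily small seed thus produces a density modulation of fixed size,
helical if $k\neq0$, after a time $\gamma^{-1}\ln(1/\varepsilon)+O(1)$. The
solution keeps the screw symmetry of the seed, so for $k\ne0$ any vortex lines
off the axis are exact helices, intertwined in groups of $\ell$. For
$\ell\le n$, write $v\simeq c\,r^{n-\ell}$ near the axis. If $c\neq0$, which we
have not proved, the linearized wave function has $\ell$ such lines at radius
$r\simeq|c\zeta/\alpha|^{1/\ell}$.

Finally, consider a cylindrical harmonic trap of frequency $\omega_r$, for which
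$V=\delta^2r^2$ with $\delta=\hbar\omega_r/2\mu$.

\statement{Theorem 4}{Let $|k|<k_*(n,\ell)$. For every sufficiently small
$\delta>0$ the channel $(\ell,k)$ of the trapped vortex is unstable. Each
unstable frequency of the uniform vortex is a limit, as $\delta\to0$, of
unstable frequencies of the trapped one.}

\noindent
Taking $k=0$ shows that, for each $n\ge2$, the sequence of stability windows of
the kind found by Pu {\it et al.} \cite{Pu} ends at a finite interaction
strength.

In summary, twisted instability is a property of the GPE for every charge
$n\ge2$, and one self-adjoint operator decides in which channels it occurs and
how many modes take part. Our method gives neither the size of the growth rate
nor the value of $\mu/\hbar\omega_r$ beyond which Theorem~4 applies. It does not
treat axial confinement, or the late stage of the decay and the turbulence
discussed in Ref.~\cite{Telles}. A quantitative form of the sector argument
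would be a natural way to approach the first two questions.

\newpage
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}
\centerline{\large\bf SUPPLEMENTARY MATERIAL}

\supp{1. Bounds on the vortex profile and on the energy}

The product $\langle\cdot,\cdot\rangle$ and the norm $\|\cdot\|$ refer to the
measure $r\,dr$. We write $A[w]$ for the quadratic form of an operator $A$,
$x_\pm=\max(\pm x,0)$, and
\[
N[w]=\langle w,\sigma w\rangle=\|u\|^2-\|v\|^2 .
\]
The form domain $X$ of $L_\ell$ consists of the pairs for which
$ue^{i(n+\ell)\theta}$ and $ve^{i(n-\ell)\theta}$ lie in $H^1(\mathbb R^2)$.
Operator inequalities are first proved for smooth functions with compact support
in $(0,\infty)$, which are dense in $X$. A lower bound on $Q_{\omega,k}$ by a
bounded potential then holds on all of $X$. A lower bound by a potential
$O(r^{-2})$ holds for those $w\in X$ with $w/r\in L^2$.

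For real $\omega$ we split
\begin{equation}
Q_{\omega,k}=T+B(\Omega),\qquad \Omega(r)=\omega-\frac{2n\ell}{r^2},
\end{equation}
where
\[
T=-\Delta_r+\frac{n^2+\ell^2}{r^2}+\rho-1,\qquad
B(x)=k^2+\begin{pmatrix}\rho-x&\rho\\ \rho&\rho+x\end{pmatrix}=B(0)-x\sigma .
\]
The matrix $B(x)$ has positive trace and determinant $k^4+2k^2\rho-x^2$. Since
$\rho<1$,
\begin{equation}
B(x)\ge0\qquad\text{if}\quad |x|\le\omega_s(k)f .
\label{Bpos}
\end{equation}
Put $h=rf'/f>0$ and $R^2=n(n+2)$. Equation~(\ref{profile}) becomes
\begin{equation}
rh'+h^2=n^2-r^2(1-\rho).
\label{riccati}
\end{equation}

\statement{Lemma 1}{For all $r>0$, \ $0<n-h<r^2/(n+2)$ \ and \
$f\ge1-R^2/r^2$.}

\pf By Eq.~(\ref{riccati}), $[r^nf(n-h)]'=r^{n+1}f(1-\rho)$. Integrating from
the axis, and using that $f$ increases and $0<1-\rho<1$, gives the first claim.

The function $f+R^2/r^2$ tends to $+\infty$ on the axis and to $1$ at infinity.
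If the second claim failed, it would have an interior minimum with value below
$1$. At that point $hf=2R^2/r^2$ and $\Delta_rf\ge-4R^2/r^4=-2hf/r^2$.
Equation~(\ref{profile}) then gives $r^2(1-\rho)\le n^2+2h<R^2$. This
contradicts $r^2(1-\rho)>r^2(1-f)>R^2$. \done

\statement{Lemma 2}{We have $T\ge\ell^2/r^2$, and
\begin{equation}
T\ge\lambda\left(\frac{R^2}{r^2}-1\right)_+
\qquad\text{for}\quad 0\le\lambda\le\frac{2\ell}{n+2}.
\label{hardy}
\end{equation}
Furthermore,
\begin{equation}
Q_{\omega,k}\ge B(\Omega_+)\qquad\text{for}\quad\omega\ge\omega_0 .
\label{high}
\end{equation}}

\pf We use the usual ground-state substitution. Let $\eta(r)$ be bounded and
piecewise smooth, with only upward jumps. Expand
$\int|\varphi'-(h-\eta)\varphi/r|^2\,r\,dr\ge0$, integrate the cross term by
parts, and use Eq.~(\ref{riccati}). The jumps contribute with the favourable
sign, and we get
\begin{equation}
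T\ge\frac{\ell^2+r\eta'+2h\eta-\eta^2}{r^2}.
\label{general}
\end{equation}
The choice $\eta=0$ gives the first claim. The constant
$\eta=\lambda(n+2)/2\le\ell$ gives $T\ge\lambda(n+2)h/r^2$. This implies
Eq.~(\ref{hardy}), because $h>0$ and $(n+2)h>R^2-r^2$.

Now take $\eta=\ell-(n-h)$ for $r^2<2n\ell$ and $\eta=\ell$ beyond. The
numerator in Eq.~(\ref{general}) is $2n\ell-r^2(1-\rho)$ in the first region and
$2\ell h$ in the second. Hence $T\ge(2n\ell/r^2-1)_+$. Together with
Eq.~(\ref{hardy}) at $\lambda=2\ell/(n+2)$, this shows that $T\ge\Omega_-$
whenever $\omega\ge\omega_0$. Equation~(\ref{high}) follows from
$Q_{\omega,k}=(T+\Omega_-\sigma)+B(\Omega_+)$. \done

We shall also use the following consequence of $\omega_0R^2\le2n\ell$ and
Lemma~1:
\begin{equation}
\Omega\le\omega\left(1-\frac{R^2}{r^2}\right)\le\omega f
\qquad\text{for}\quad0\le\omega\le\omega_0 .
\label{Omega}
\end{equation}

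\supp{2. Absence of real modes above the sound threshold}

Here we prove Theorem~2. Suppose that $w$ is a mode with real frequency
$|\omega|>\omega_s(k)$. The equations are real, so we may take $w$ real.

{\bf Far field:} Lemma~1 gives $1-\rho=O(r^{-2})$. Therefore
\[
(\sqrt r\,w)''=\left[B_\infty+O(r^{-2})\right]\sqrt r\,w,\qquad
B_\infty=k^2+\begin{pmatrix}1-\omega&1\\1&1+\omega\end{pmatrix}.
\]
The eigenvalues of $B_\infty$ are $k^2+1\pm\sqrt{1+\omega^2}$. Since
$|\omega|>\omega_s(k)$, they have the form $\kappa^2$ and $-q^2$ with
$\kappa,q>0$. The first has eigenvector $e_+=(1,\omega+\sqrt{1+\omega^2})$.

The associated first-order system is an integrable perturbation of a constant
system with simple eigenvalues $\pm\kappa,\pm iq$. By Levinson's theorem
\cite{CL} it has a basis of solutions asymptotic to those of the constant
system. Only the multiples of the decaying one are square integrable. After
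normalization, $\sqrt r\,w=e^{-\kappa r}[e_++o(1)]$, with derivative
$-\kappa e^{-\kappa r}[e_++o(1)]$.

Set $x=(a,b)=w/f$ and $y=-r\rho\,x'$. Since $f'/f\to0$, the directions of both
$x$ and $y$ tend to that of $e_+$. Equation~(\ref{bdg}) reads
\begin{equation}
-x'=\frac{y}{r\rho},\qquad -y'=r\rho\,Mx,\qquad
M=\beta+\begin{pmatrix}\rho-\Omega&\rho\\ \rho&\rho+\Omega\end{pmatrix},
\qquad\beta=k^2+\frac{\ell^2}{r^2}.
\label{system}
\end{equation}

{\bf Invariant sectors:} we use a standard positivity principle. Let $K(r)$,
$r\le r_1$, be closed convex cones that do not shrink as $r$ decreases, with
$M(r)K(r)\subset K(r)$. If $x$ and $y$ lie in $K(r_1)$ at $r=r_1$, they lie in
$K(r)$ at smaller $r$. Indeed, this holds for every Picard iterate of
\[
x(r)=x(r_1)+\int_r^{r_1}\frac{y}{s\rho}\,ds,\qquad
y(r)=y(r_1)+\int_r^{r_1}s\rho\,Mx\,ds .
\]
In each case below $e_+$ is interior to the outermost cone, so the principle
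applies from a large $r_1$. Note that
\begin{equation}
M\binom11=(\beta+2\rho)\binom11+\Omega\binom{-1}1,\qquad
M\binom{-1}1=\beta\binom{-1}1+\Omega\binom11 .
\label{edges}
\end{equation}
For $\omega>0$ let $r_c=\sqrt{2n\ell/\omega}$, so that $\Omega>0$ exactly for
$r>r_c$.

{\bf Case $\omega>0$, $\omega\ge\omega_0$:} by Eq.~(\ref{edges}) the cone
$|a|\le b$ is invariant for $r>r_c$. Hence $|u|\le v$ wherever $\Omega>0$, and
$u+v>0$ at large $r$. Equation~(\ref{high}) gives the contradiction
\[
0=Q_{\omega,k}[w]\ge
\int_0^\infty\left[\rho(u+v)^2+\Omega_+(v^2-u^2)\right]r\,dr>0 .
\]

{\bf Case $0<\omega<\omega_0$:} first let $r\ge r_c$. Here $r_c>R$, so
$U=1-R^2/r^2$ lies in $(0,1)$. We have $\Omega\le\omega U$ and $\rho\ge U^2$.
Also $\beta\ge\omega^2(1-U)/4$, because $\ell\ge\omega(n+2)/2$. If $U\ge1/2$,
then $2U^2\ge\omega U$ since $\omega<1$. If $U\le1/2$, then
$\beta+2\rho\ge\omega^2/8+2U^2\ge\omega U$. In both cases
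\[
\beta+2\rho\ge\Omega\ge0 .
\]
The matrix $M$ sends $(1,1)$ to $(\beta+2\rho-\Omega,\beta+2\rho+\Omega)$ and
$(0,1)$ to $(\rho,\beta+\rho+\Omega)$. So the cone $0\le a\le b$ is invariant
for $r\ge r_c$.

For $r<r_c$ write
\[
M=\beta+\rho+\sqrt{\Omega^2+\rho^2}
\begin{pmatrix}\cos2\vartheta&\sin2\vartheta\\
\sin2\vartheta&-\cos2\vartheta\end{pmatrix},\qquad
\cot2\vartheta=\frac{2n\ell-\omega r^2}{r^2\rho},
\]
with $0<\vartheta<\pi/4$. The last matrix is the reflection in the line of polar
angle $\vartheta$. Let $K(r)$ be the sector of polar angles
\begin{equation}
\left[\,2\vartheta(r)-\frac\pi2,\ \frac\pi2\,\right].
\end{equation}
It is convex, since its opening is less than $\pi$, and the reflection maps it
onto itself. As $M$ is a positive combination of the identity and this
reflection, $MK\subset K$. When $r$ decreases, the numerator of $\cot2\vartheta$
grows and its denominator falls, so $\vartheta$ decreases and $K(r)$ widens.
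Each $K(r)$ also contains the cone $0\le a\le b$. The principle therefore
applies all the way to the axis.

All these cones lie in the half-plane $a\ge0$. The first component of $Mx$ is
thus nonnegative, and by Eq.~(\ref{system}) the first component of $y$ stays
above a constant $c_1>0$ as $r$ decreases. Then $-a'\ge c_1/(r\rho)$, which
gives $a\ge c_2r^{-2n}$ and $u\ge c_3r^{-n}$ near the axis, with $c_2,c_3>0$.
Such a $u$ is not square integrable.

{\bf Case $\omega<0$:} now $\Omega<0$ everywhere, and by Eq.~(\ref{edges}) the
cone $|b|\le a$ is invariant for all $r$. It lies in $a\ge0$, so the preceding
paragraph gives the same contradiction. This proves Theorem~2. \done

\supp{3. Real modes below the sound threshold}

\statement{Lemma 3}{Let $\ell\ge2$. Every mode with real frequency
$|\omega|\le\min\{\omega_s(k),\omega_0\}$ has $N[w]<0$.}

\pf Put $\tilde\Omega=\omega(1-R^2/r^2)$, so that
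\[
Q_{\omega,k}=T+B(\tilde\Omega)+\frac{2n\ell-\omega R^2}{r^2}\,\sigma .
\]
Let $s=1$ if $\omega\ge0$ and $s=-1$ otherwise. For $r\ge R$, Lemma~1 and
Eq.~(\ref{Bpos}) give $B(\tilde\Omega)\ge0$. For $r<R$ we use
$B(\tilde\Omega)\ge-\tilde\Omega\sigma$. Together,
\[
B(\tilde\Omega)\ge|\omega|\left(R^2/r^2-1\right)_+s\sigma .
\]
On the component with $s\sigma=-1$, this negative term is compensated by
Eq.~(\ref{hardy}) with $\lambda=|\omega|$. On the other component we use
$T\ge\ell^2/r^2\ge4/r^2$. Hence $T+B(\tilde\Omega)\ge2(1+s\sigma)/r^2$, that is,
\begin{equation}
Q_{\omega,k}\ge\frac{2+d\,\sigma}{r^2},\qquad d=2n\ell-\omega R^2+2s .
\label{signature}
\end{equation}
Here $d\ge2$: for $s=1$ because $\omega R^2\le2n\ell$, and for $s=-1$ because
$2n\ell\ge4$.

Let $\chi=\min(r,r_1)$. Since $Q_{\omega,k}w=0$, testing the equation with
$\chi^2w$ gives $Q_{\omega,k}[\chi w]=\|\chi'w\|^2\le\|w\|^2$. Apply
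Eq.~(\ref{signature}) to $\chi w$ and let $r_1\to\infty$. By dominated
convergence $\|w\|^2\ge2\|w\|^2+d\,N[w]$, so $N[w]\le-\|w\|^2/d$. \done

\supp{4. Counting the unstable modes}

{\bf Upper bound:} fix $k$ and a real number $\lambda$, and put
$Q=Q_{\lambda,k}$. The eigenvalues of $\sigma Q$ are the mode frequencies minus
$\lambda$. Let $P$ be the spectral projection of $Q$ onto $(-\infty,0)$.

Let $F$ be a finite-dimensional invariant subspace of $\sigma Q$ on which all
eigenvalues have positive imaginary part. The flow $i\dot w=\sigma Qw$ conserves
$Q[w]$, and on $F$ it tends to zero as $t\to-\infty$. Hence $Q[w]=0$ on $F$. If
$w\in F$ and $Pw=0$, this forces $Qw=0$ and so $w=0$. Thus
\begin{equation}
\text{number of unstable modes}\le{\rm rank}\,P .
\label{upper}
\end{equation}

Two classes of channels are stable as a result. First, $L_\ell\ge0$ for
$\ell=0,1$ and $\ell\ge2n-1$; see Ref.~\cite{OS} and Sec.~3 of
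Ref.~\cite{delPino}. Second, if $\omega_s(k)\ge\omega_0$, then
Eqs.~(\ref{high}), (\ref{Omega}) and (\ref{Bpos}) give
\begin{equation}
Q_{\omega_0,k}\ge0 .
\label{stable}
\end{equation}

For the rest of this section let $\ell\ge2$,
$\omega_s=\omega_s(k)\le\omega_0$, $Q=Q_{\omega_s,k}$ and $\nu={\rm rank}\,P$.

{\bf Finiteness of $\nu$:} at $\omega=\omega_s$ the matrix $M$ of
Eq.~(\ref{system}) is nonnegative beyond some radius $r_1$. For $k\ne0$ this
follows from Eqs.~(\ref{Omega}) and (\ref{Bpos}). For $k=0$ it follows from
$\det M=\beta(\beta+2\rho)-\Omega^2=2\ell^2/r^2+O(r^{-4})$. Expanding
$\int_{r_1}^\infty|w'-hw/r|^2r\,dr\ge0$ then shows that the region $r>r_1$
contributes at least $-h(r_1)|w(r_1)|^2$ to $Q[w]$. So $Q$ is bounded below by
the form of a Robin problem on a disc, which has finitely many negative
eigenvalues. Hence $\nu<\infty$. Let $\phi_1,\dots,\phi_\nu$ be orthonormal
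eigenvectors of $Q$ spanning the range of $P$.

{\bf Lower bound:} we use Pontryagin's theorem \cite{Pontryagin}. A bounded
self-adjoint operator in a Pontryagin space with $\nu$ negative squares has a
$\nu$-dimensional invariant subspace on which the inner product is nonpositive
and all eigenvalues have nonpositive imaginary part. Since $Q$ need not be
invertible, we regularize it first.

For small $\epsilon>0$ the operator $Q_\epsilon=Q+\epsilon$ is invertible and
has the same negative spectral projection $P$. Its form makes $X$ a Pontryagin
space with $\nu$ negative squares, in which $Q_\epsilon^{-1}\sigma$ is bounded,
injective and self-adjoint. Let $E_\epsilon$ be the subspace given by the
theorem. It is mapped onto itself by $Q_\epsilon^{-1}\sigma$. So it is invariant
under $\sigma Q_\epsilon$, whose eigenvalues there have nonnegative imaginary
part.

For $w\in E_\epsilon$, nonpositivity applied to $w$ and to
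$Q_\epsilon^{-1}\sigma w$ gives
\begin{equation}
Q_\epsilon[w]\le0,\qquad
\langle\sigma w,Q_\epsilon^{-1}(1-P)\sigma w\rangle\le C\|P\sigma w\|^2 .
\label{two}
\end{equation}
Here and below $C$ is independent of $\epsilon$. The first inequality gives
$\|w\|_X\le C\|w\|$. The squared norm of the dual space $X^*$ is equivalent to
the form of $(|Q|+1)^{-1}$, so the second gives
$\|\sigma w\|_{X^*}\le C\|P\sigma w\|$. Since
$\|w\|^2\le\|\sigma w\|_X\|\sigma w\|_{X^*}$ and $\|\sigma w\|_X=\|w\|_X$, we
obtain
\begin{equation}
\|w\|_X\le C\|P\sigma w\|\qquad\text{on }E_\epsilon .
\end{equation}

Consequently $E_\epsilon$ has a basis $w_i^\epsilon$ with
$P\sigma w_i^\epsilon=\phi_i$, bounded in $X$. The matrix of
$\sigma Q_\epsilon$ in this basis is
$A^\epsilon_{ji}=\langle Q_\epsilon\phi_j,w_i^\epsilon\rangle$, which is also
bounded. Along a sequence $\epsilon\to0$ we have
$w_i^\epsilon\rightharpoonup w_i$ in $X$ and $A^\epsilon\to A$. The $w_i$ are
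independent because $P\sigma w_i=\phi_i$. They satisfy
$\sigma Qw_i=\sum_jA_{ji}w_j$, and the eigenvalues of $A$ have nonnegative
imaginary part. Every $w$ in their span obeys
\begin{equation}
Q[w]\le0,\qquad \sigma w\perp\ker Q .
\label{limit}
\end{equation}
The first property holds because $Q$ is a nonnegative form plus one of finite
rank, and so is weakly lower semicontinuous. The second holds because, by
Eq.~(\ref{two}), the component of $\sigma w_i^\epsilon$ in $\ker Q$ is
$O(\sqrt\epsilon)$.

Suppose that $A$ has a real eigenvalue $\lambda$. Then some $w$ in the span is a
mode of real frequency $\omega_s+\lambda$. Theorem~2 gives
$|\omega_s+\lambda|\le\omega_s$, so $\lambda\le0$, and Lemma~3 gives $N[w]<0$.
If $\lambda<0$, then $Q[w]=\lambda N[w]>0$, contrary to Eq.~(\ref{limit}). If
$\lambda=0$, then $w\in\ker Q$, and Eq.~(\ref{limit}) gives $N[w]=0$, again a
contradiction. All $\nu$ eigenvalues of $A$ therefore have positive imaginary
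part. With Eq.~(\ref{upper}), this proves Theorem~1(b). \done

\supp{5. The band of unstable wavenumbers}

{\bf A single band:} for $\ell=0,1$ we have $k_*=0$ by Sec.~4, so let
$\ell\ge2$. By Eq.~(\ref{stable}) we need only consider
$\omega=\omega_s(k)\in[0,\omega_0]$. Then
$k^2=G(\omega)\equiv\sqrt{1+\omega^2}-1$, an increasing function of $\omega$.
Let $-\Lambda(\omega)$ be the bottom of the spectrum of $L_\ell-\omega\sigma$;
it is continuous in $\omega$. By Theorem~1(b) the channel is unstable exactly
when $\Lambda(\omega)>G(\omega)$.

Suppose that this holds at $\omega$. Since $\nu$ is finite, $-\Lambda(\omega)$
is an eigenvalue. Its normalized eigenvector $w$ is a mode of frequency $\omega$
and wavenumber $\sqrt{\Lambda(\omega)}$, and it lies below the sound threshold
for that wavenumber. Lemma~3 gives $N[w]<0$. Using $w$ as a trial function at
any $\omega'\in[0,\omega)$, we find
\[
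\Lambda(\omega')\ge\Lambda(\omega)-(\omega-\omega')N[w]
>\Lambda(\omega)>G(\omega)>G(\omega').
\]
The set where $\Lambda>G$ is open in $[0,\omega_0]$, and by Eq.~(\ref{stable})
it omits $\omega_0$. It is therefore an interval $[0,\omega_*)$, possibly empty,
with $\omega_*\le\omega_0$. Setting $k_*^2=G(\omega_*)$ proves Theorem~1(a).

If $k_*>0$, we have also shown that $\Lambda$ decreases strictly to $k_*^2$ on
$[0,\omega_*)$. Each $k$ with $k_*^2<k^2<\Lambda(0)$ thus carries a real mode
with $0<\omega<\omega_*$ and energy $\omega N[w]<0$. This is the bound helical
wave described in the letter.

{\bf Explicit bound:} let $2\le\ell\le n$. We build a trial function from the
translation mode. Put
\[
Z=(rf'-nf,\ rf'+nf)=f\,(h-n,\ h+n),\qquad w=r^{-\ell}Z .
\]
Differentiating the stationary GPE with respect to position gives $L_1(Z/r)=0$,
and Eq.~(\ref{profile}) gives $rZ'+n\sigma Z=-r^2f(1-\rho)\,(1,1)$. Since
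$L_\ell-L_1=[\ell^2-1+2n(\ell-1)\sigma]/r^2$,
\begin{equation}
L_\ell w=2(\ell-1)r^{-\ell-2}(rZ'+n\sigma Z)
=-2(\ell-1)r^{-\ell}f(1-\rho)\,(1,1).
\end{equation}
Near the axis $u=O(r^{n+2-\ell})$ and $v=2n\alpha r^{n-\ell}[1+O(r^2)]$. At
infinity $w=O(r^{-\ell})$ and $w'=O(r^{-\ell-1})$. So $w\in X$, and no boundary
terms arise below.

Let $I=\int_0^\infty\rho\,r^{1-2\ell}dr$. Integrating by parts with
$r\rho'=2h\rho$, and using $h^2<nh$ and $\rho<1$, we get
\begin{align*}
N[w]&=-4n\int h\rho\,r^{1-2\ell}dr=-4n(\ell-1)I,\\
\|w\|^2&=2\int(n^2+h^2)\rho\,r^{1-2\ell}dr<2n(n+\ell-1)I,\\
L_\ell[w]&=-4(\ell-1)\int h\rho(1-\rho)\,r^{1-2\ell}dr\\
&=-4(\ell-1)^2\int\left(\rho-\tfrac12\rho^2\right)r^{1-2\ell}dr
<-2(\ell-1)^2I .
\end{align*}
Hence Eq.~(\ref{explicit}) makes the form of the operator (\ref{criterion})
negative on $w$. It also implies $\omega_s(k)\le(\ell-1)/2n\le\omega_0$, so
Theorem~1(b) applies. Together with the stable channels of Sec.~4, this proves
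Theorem~1(c). \done

\supp{6. Trapped condensates and nonlinear growth}

For $V=\delta^2r^2$ with $\delta$ small, let $f_\delta$ be the positive,
decaying vortex profile. Let $H_\delta$ be the operator $L_\ell+k^2+V$ with
$\rho$ replaced by $f_\delta^2$, so that $H_0=L_\ell+k^2$.

We first check that $f_\delta\to f$ locally uniformly. The maximum principle
gives $f_\delta\le1$. By elliptic estimates, subsequences then converge locally
to regular solutions $g$ of Eq.~(\ref{profile}) with $0\le g\le1$. Since
$f_\delta>0$,
\begin{equation}
-\Delta_r+n^2/r^2+V+f_\delta^2-1\ge0 .
\label{trappos}
\end{equation}
This passes to the limit on compactly supported functions, which excludes $g=0$.
A solution that starts as a positive multiple of $r^n$ and differs from $f$
either changes sign or is unbounded \cite{Herve}. Hence $g=f$.

\statement{Lemma 4}{Let $0\le\delta_j\to0$ and $\omega_j\to\omega$, with
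${\rm Im}\,\omega>0$. If $\|w_j\|=1$ and
$\|(H_{\delta_j}-\omega_j\sigma)w_j\|\to0$, then a subsequence of $w_j$
converges weakly to a (nonzero) mode of the uniform vortex with frequency
$\omega$.}

\pf Take the product with $w_j$. The imaginary part gives $N[w_j]\to0$, and then
the real part gives $H_{\delta_j}[w_j]\to0$. So $w_j$ is bounded in $X$. A
subsequence converges, weakly in $X$ and locally in $L^2$, to a solution $w$ of
Eq.~(\ref{bdg}).

Suppose that $w=0$. We have $H_\delta\ge-1$ and, by Eq.~(\ref{trappos}),
$H_\delta\ge-2n\ell/r^2$. A fixed smooth partition
$\chi_1^2+\chi_2^2=1$, subordinate to $r<2$ and $r>1$, combines these into
$S_j\equiv H_{\delta_j}+C/(1+r^2)\ge0$. Since $w_j\to0$ locally,
$S_j[w_j]\to0$. Also $S_j[\sigma w_j]\le S_j[w_j]+2$, because $\sigma$ only
changes the sign of the off-diagonal term. The Cauchy--Schwarz inequality gives
\[
|\omega_j|=|\langle\sigma w_j,S_jw_j\rangle|+o(1)
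\le S_j[\sigma w_j]^{1/2}S_j[w_j]^{1/2}+o(1)\to0 ,
\]
which contradicts $\omega\ne0$. \done

With $\delta_j=0$, the lemma shows that $\sigma H_0-\omega$ is semi-Fredholm for
${\rm Im}\,\omega>0$. It is invertible for large ${\rm Im}\,\omega$, because
$\sigma H_0$ is a bounded perturbation of a self-adjoint operator. By the
stability theory of the index \cite{Kato}, the spectrum of each channel in the
upper half-plane consists of isolated eigenvalues, namely those counted in
Theorem~1.

{\bf Proof of Theorem 4:} let $w$ be an unstable mode of the uniform vortex with
frequency $\omega_1$. Let $D$ be any closed disc about $\omega_1$ that lies in
the open upper half-plane and contains no other eigenvalue. By Lemma~4 there is
$c_0>0$ such that $\|(H_\delta-\omega\sigma)\varphi\|\ge c_0\|\varphi\|$ for all
$\omega\in\partial D$ and all small $\delta$.

Suppose that, along a sequence $\delta\to0$, the trapped vortex has no
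eigenvalue in $D$. As $H_\delta$ has compact resolvent,
$(H_\delta-\omega\sigma)^{-1}$ is then analytic on $D$. By the maximum principle
its norm at $\omega_1$ is at most $1/c_0$. Now take $\varphi=\chi(r/r_1)w$, with
$\chi$ a smooth cutoff equal to $1$ near the origin. Letting $\delta\to0$ and
then $r_1\to\infty$ gives $(H_\delta-\omega_1\sigma)\varphi\to0$ while
$\|\varphi\|\to\|w\|$. This contradicts the bound. \done

{\bf Proof of Theorem 3:} we follow Grenier's method of high-order approximate
solutions \cite{Grenier}. We work in $H^2$ over one axial period $2\pi/|k|$, or
over any period if $k=0$. This space is an algebra and embeds in $L^\infty$.
With $\Phi=(\psi-\psi_n,\psi^*-\psi_n^*)$ the GPE reads
\[
i\partial_t\Phi=\mathcal A\Phi+\mathcal F(\Phi).
\]
Here $\mathcal F$ consists of quadratic and cubic terms, whose coefficients have
bounded derivatives. The operator $\mathcal A$ differs from $-\sigma\nabla^2$ by
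a bounded operator on $H^2$, so $\|e^{-i\mathcal At}\|\le e^{\Gamma t}$ for some
$\Gamma$ and all $t\ge0$. In each channel $\mathcal A$ acts as
$\sigma(L_\ell+k^2)$.

Choose $J\ge1$ with $(J+1)\gamma>\Gamma+1$, and set
\[
\Phi_{\rm app}=\sum_{1\le p+q\le J}\zeta^p\,\zeta^{*q}\,\Phi_{pq},
\]
where $\Phi_{10}=(ue^{in\theta},ve^{-in\theta})e^{i(\ell\theta+kz)}$ and
$\Phi_{01}=(v^*e^{in\theta},u^*e^{-in\theta})e^{-i(\ell\theta+kz)}$. For
$p+q\ge2$ we must solve
\[
(p\omega-q\omega^*-\mathcal A)\Phi_{pq}=\mathcal F_{pq}.
\]
The source is a polynomial in terms of lower order, and lies in the channel
$((p-q)\ell,(p-q)k)$. By the choice of the mode, the spectrum in that channel
has imaginary part at most $\gamma$, whereas
${\rm Im}(p\omega-q\omega^*)\ge2\gamma$. So there is a unique solution in $H^2$.
By uniqueness, the two components of $\Phi_{\rm app}$ are complex conjugates. It
solves the equation with an error $O(|\zeta|^{J+1})$ in $H^2$ for
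$|\zeta|\le1$.

Let $\Phi$ be the exact solution with $\Phi(0)=\Phi_{\rm app}(0)$, and put
$Y(t)=\|\Phi-\Phi_{\rm app}\|_{H^2}$. While $|\zeta|$ and $Y$ stay below a small
constant, $\mathcal F$ has Lipschitz constant at most $1$, and
\[
Y(t)\le\int_0^te^{\Gamma(t-s)}\left[Y(s)+C|\zeta(s)|^{J+1}\right]ds .
\]
Since $|\zeta|=\varepsilon e^{\gamma t}$, Gronwall's inequality gives
$Y\le C|\zeta|^{J+1}$. By continuity, the solution exists and obeys this bound
until $|\zeta|$ reaches a small $\zeta_0$ independent of $\varepsilon$.
Equation~(\ref{nonlinear}) follows from the embedding in $L^\infty$.

If $u+v$ vanished identically, adding the two components of Eq.~(\ref{bdg})
would give $(\omega-2n\ell/r^2)u=0$, and so $w=0$. Finally, $\psi e^{-in\theta}$
initially depends on $\theta$ and $z$ only through $e^{i(\ell\theta+kz)}$.
Uniqueness of solutions preserves this property, which is the screw symmetry
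used in the letter. \done

\end{document}
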